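# Torsion-free groups with multiple context-free word problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated torsion-free group has multiple context-free word problem if and only if it is a free product of virtually abelian groups. This answers a question of Ho for all virtually torsion-free groups. We also prove the conjectures of Gilman, Kropholler and Schleimer on $F_2\times\mathbb Z$ and on right-angled Artin groups, and answer their questions on surface groups and on distortion.

## 1. Introduction

The word problem of a group with finite symmetric generating set $X$ is the set of words in $X^*$ that represent $1$. It is context-free exactly when the group is virtually free [MuS, Du]. Elder, Kambites and Ostheimer [EKO] proved that it is a blind counter language exactly when the group is virtually abelian.

Call a finitely generated group *MCF* if its word problem is multiple context-free in the sense of [SMFK]. Ho [Ho, Question 4] asked which groups are MCF. To my knowledge, the best previous results are the following.

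- $\mathbb Z^2$ is MCF (Salvati [Sa]), and so is every $\mathbb Z^n$ (Ho [Ho]).
- The class is closed under finite graphs of groups with finite edge groups (Kropholler–Spriano [KS]).
- Virtually nilpotent MCF groups are virtually abelian. Fundamental groups of finite-volume hyperbolic 3-manifolds are not MCF. Nor are right-angled Artin groups whose graph has an induced square or an induced path on four vertices (Gilman–Kropholler–Schleimer [GKS]).
- MCF groups have decidable rational subset membership (Duncan–Elder–Frenkel–Lyu [DEFL]).

Our main result is a classification.

**Theorem A.** *A finitely generated torsion-free group is MCF if and only if it is a free product of finitely many virtually abelian groups. A finitely generated virtually torsion-free group is MCF if and only if it is virtually a free product of free abelian groups.*

By Selberg's lemma, this covers all finitely generated linear groups in characteristic zero. I do not obtain the classification for groups that are not virtually torsion-free, but the next theorem needs no hypothesis on torsion.

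**Theorem B.** *Let $G$ be an MCF group.*

1. *Every finitely generated subgroup of $G$ is undistorted.*
2. *If $G$ has a central element of infinite order, then $G$ is virtually abelian.*
3. *If $G$ is hyperbolic, then $G$ is virtually free.*

Parts 1 and 3 answer the questions in [GKS] on distortion and on closed surface groups. Part 2 proves their conjecture that $F_2\times\mathbb Z$ is not MCF. It therefore also proves their conjecture that a right-angled Artin group is MCF exactly when its graph is a disjoint union of cliques.

**Method.** The key idea of [EKO] is to bound linearly what a nondeterministic device needs to do unobserved. Cutting and pasting computations then bounds the growth of the group, and Gromov's theorem applies. Sections 2 and 3 carry this out for derivation trees, which controls centralisers. Sections 4–6 use semilinearity and the same linear bound to prove relative hyperbolicity. Sections 7 and 8 exclude the one-ended case.

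The usual pumping lemma fails for these languages [KKMSY]. We use idempotent loops instead, an idea from the theory of two-way transducers [BGMP].

## 2. Grammars and linear bounds

A multiple context-free grammar of dimension $k$ has finitely many nonterminals, each deriving tuples of words of a fixed arity at most $k$. The start symbol has arity one. There are finitely many rules
$$A(\alpha_1,\dots,\alpha_a)\leftarrow B_1(\mathbf x_1),\dots,B_b(\mathbf x_b),$$
where the $\alpha_i$ are words in letters and in the variables on the right. We may assume that each variable occurs exactly once on the left.

Languages of dimension $k$ are closed under homomorphisms, inverse homomorphisms and intersection with regular languages [SMFK]. Hence being MCF is independent of the generating set, and passes to finitely generated subgroups and finite-index overgroups [GKS].

A *context* is a derivation tree with one subtree replaced by a hole. It maps tuples to tuples. Its *shape* is the map obtained by erasing its letters. There are finitely many shapes. A *loop* is a context with the same nonterminal at its root and its hole. A *piece* is a subtree or a context.

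Let $e=(e_1,\dots,e_a)$ be an idempotent shape, and let $J=\{j:e_j\text{ is nonempty}\}$. Comparing variables in $e\circ e=e$ shows that, for $j\in J$, the word $e_j$ contains $x_j$ and no other $x_i$ with $i\in J$.

Let $c,d$ be loops of shape $e$ at the same nonterminal. The components of $d(\mathbf z)$ outside $J$ do not depend on $\mathbf z$. So there are words $\ell_j(c,d)$ and $r_j(c,d)$ with $(cd)(\mathbf z)_j=\ell_j(c,d)\,d(\mathbf z)_j\,r_j(c,d)$ for $j\in J$. By induction,
$$(c_0\cdots c_n)(\mathbf z)_j=\ell_j(c_0,c_1)\cdots\ell_j(c_{n-1},c_n)\;c_n(\mathbf z)_j\;r_j(c_{n-1},c_n)\cdots r_j(c_0,c_1).\tag{1}$$
The components outside $J$ depend only on $c_0$. In particular, replacing $c$ by $c^{s+1}$ inserts $s$-th powers of fixed words at fixed places in the derived word. Together, these words consist of the letters of $c$.

**Lemma 2.1.** *Fix a grammar, and call some letters marked.*

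(a) *For each $q$, a piece with sufficiently many marked letters contains $q$ consecutive loops of the same idempotent shape, each containing a marked letter.*

(b) *There is $C$ such that a tree with $n$ marked letters and more than $C(n+1)$ letters contains two consecutive loops of the same idempotent shape, each containing a letter but no marked letter.*

(c) *Given $q$ and $\varepsilon>0$, there is $B$ with the following property. A tree with at least $B$ letters, of which a proportion at least $\varepsilon$ is marked, contains $q$ loops as in (a) with at most $B$ letters in total.*

*Proof.* (a) In a subtree, always descend to the child with the most marked letters. Branching is bounded, so this path divides into many contexts that each contain a marked letter. In a context, either the path to the hole divides in this way, or some side subtree has many marked letters. Select many division nodes with the same nonterminal, colour pairs of them by the shape between them, and apply Ramsey's theorem.

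(b) Enlarge a set of $n$ nodes by adding the root and all lowest common ancestors. The resulting set has $O(n+1)$ nodes, and its removal leaves $O(n+1)$ pieces. Do this for the nodes that produce marked letters. If $C$ is large, some unmarked piece has many letters. Apply (a) to it, now counting all letters.

(c) Let $l$ be the number of letters. Repeatedly removing a minimal subtree with more than a small fixed multiple of $B$ letters cuts the tree into $O(l/B)$ connected parts, each with at most $B$ letters. Apply the construction in (b) to their roots. For large $B$, one of the resulting pieces has at least a fixed multiple of $\varepsilon B$ marked letters. Apply (a). ∎

**Proof of Theorem B(1).** Let $Y$ be a finite symmetric generating alphabet of the subgroup, disjoint from $X$. Take a grammar for $\{wv:w\in X^*,\ v\in Y^*,\ wv=_G1\}$ and mark the letters of $X$. Given $w$ representing an element of the subgroup, choose $v$ shortest.

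If $|wv|>C(|w|+1)$, delete one of the two loops given by Lemma 2.1(b). Their combined shape is unchanged, so $w$ is unchanged, while $v$ becomes shorter. This is a contradiction. ∎

A *linear set* is a set $v+\mathbb Np_1+\dots+\mathbb Np_r$, and the $p_i$ are its *periods*. A *semilinear set* is a finite union of linear sets. Semilinear sets are closed under intersections and linear images.

**Lemma 2.2.** *Suppose the word problem of $G$ has dimension $k$, and let $g_i,x_i\in G$. The set of $(n_1,\dots,n_r)\in\mathbb N^r$ with $x_0g_1^{n_1}x_1\cdots g_r^{n_r}x_r=1$ is a finite union of linear sets whose periods each have at most $2k$ nonzero entries.*

*Proof.* The corresponding words $a_1^{n_1}\cdots a_r^{n_r}$ form a language of dimension $k$. Parikh's theorem, with its usual proof, gives a semilinear representation whose periods are the letter counts of loops occurring in derivations.

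The output of a loop has at most $2k$ maximal strings of letters. None contains two different letters, since iterating the loop would otherwise produce arbitrarily many changes of letter. ∎

## 3. Central elements force polynomial growth

**Proof of Theorem B(2).** Let $z$ be central of infinite order. Include $z^{\pm1}$ and $1$ among the generators, and fix a grammar of dimension $k$ for the word problem. Let $V(r)$ be the size of the ball of radius $r$. Constants below are independent of $d$.

*The test word.* Let $T_2$ and $T_3$ be the complete binary and ternary trees of depth $d$. For each non-root vertex $v$, choose independently a uniformly random element of the ball of radius $2^d$. Write it as a word $y_v$ of length exactly $2^d$.

Put $w(v)=z^{3^d}$ at the leaves of $T_2$, and $w(v)=z^{-2^d}$ at the leaves of $T_3$. We call these words the leaf blocks. At every other vertex put
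$$w(v)=\prod_{v'\text{ a child of }v}y_{v'}\,w(v')\,y_{v'}^{-1}.$$
Let $w$ be the product of the two root words. Then $w=_G1$ and $|w|=O(6^d)$.

For each nonterminal that occurs in a derivation, fix a context leading to it from the start symbol. Substituting into this context shows that the factors $w_1,\dots,w_a$ of $w$ derived at any node satisfy, in some order, one of finitely many equations
$$u_0w_1u_1\cdots w_au_a=_G1,\qquad a\le k.\tag{2}$$

Fix such an equation and disjoint intervals of positions for the $w_i$. Suppose that, for some $v$, one of $y_v,y_v^{-1}$ lies inside an interval and the other is disjoint from all the intervals. Then (2) determines $y_v$ from the other choices, so it holds with probability at most $1/V(2^d)$.

There are $O(6^{2kd})$ choices of equation and intervals. Hence, for a suitable $C$, if
$$V(2^d)>C\,6^{2kd},\tag{3}$$
we can choose the $y_v$ so that no instance of (2) of this kind holds. We show that this is impossible for large $d$.

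*A balanced node.* Descending a derivation tree of $w$, we find a node that derives a proportion $\alpha\in[\varepsilon,1/2]$ of the letters in the leaf blocks of $T_2$. Here $\varepsilon>0$ depends only on the grammar. Let $\beta$ be the corresponding proportion for $T_3$. Let $I$ be the union of the intervals derived at this node. These intervals have at most $2k$ endpoints.

Call a non-root vertex $v$ *broken* if an endpoint lies in, or at an end of, $y_v$ or $y_v^{-1}$. There are at most $4k$ broken vertices. For an unbroken non-root vertex, both words lie in $I$ or both lie outside $I$. Colour it black in the first case, and colour all other vertices white.

Suppose an unbroken non-root vertex $v$ and an unbroken child $v'$ have different colours. Then one endpoint lies between $y_v$ and $y_{v'}$, and another lies between $y_{v'}^{-1}$ and $y_v^{-1}$. This pair determines $v$, as the lowest vertex whose word contains both. So the number of edges with differently coloured ends is at most some $K=K(k)$.

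Let $\Sigma_b$ be the set of sums of at most $K$ numbers $\pm b^{-j}$ with $j\ge0$. The proportion of black leaves in $T_b$ belongs to $\Sigma_b$. With $O(1)$ exceptions, a leaf block lies inside $I$ if its leaf is black and outside $I$ if it is white. Thus $\alpha$ is within $O(2^{-d})$ of $\Sigma_2$, and $\beta$ is within $O(3^{-d})$ of $\Sigma_3$.

Both sets are compact, and
$$\Sigma_2\cap\Sigma_3\subseteq\mathbb Z[1/2]\cap\mathbb Z[1/3]=\mathbb Z.$$
Hence $|\alpha-\beta|\ge\delta$ for a constant $\delta>0$ and all large $d$.

*The contradiction.* After the leaf blocks are deleted, any factor of $w$ freely reduces to length $O(d2^d)$. Since $z$ is central, (2) shows that $z^{(\alpha-\beta)6^d}$ has length $O(d2^d)$. For large $d$ this contradicts Theorem B(1).

Thus (3) fails for all large $d$, and $G$ has polynomial growth. By Gromov's theorem [Gr] it is virtually nilpotent, and by [GKS] it is virtually abelian. ∎

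## 4. Flats and big powers

In Sections 4–6, $G$ is torsion-free and its word problem has dimension $k$.

**Lemma 4.1.** *There are an integer $N\ge2$ and a conjugation-invariant family of nontrivial subgroups, called flats, with these properties.*

- *Each nontrivial element lies in exactly one flat.*
- *Each flat is its own normaliser.*
- *Each flat $P$ has an abelian normal subgroup $A_P$ of index dividing $N$, and $A_{gPg^{-1}}=gA_Pg^{-1}$.*

*Proof.* If $e_1,\dots,e_r$ is a basis of a free abelian subgroup, Lemma 2.2 applied to $e_1^{n_1}\cdots e_r^{n_r}(e_1\cdots e_r)^{-n_0}=1$ gives $r<2k$.

For $a,b\neq1$, write $a\sim b$ if some nonzero powers of $a$ and $b$ commute. If $a\sim b\sim c$, suitable powers of the three generate a group with infinite centre. By Theorem B(2) it is virtually abelian, so $a\sim c$.

Fix an equivalence class, and let $P$ be its stabiliser under conjugation. Then $P$ contains the class. Choose $A_0\cong\mathbb Z^r$ of maximal rank with all its nontrivial elements in the class. Every element of the class has a power that centralises a finite-index subgroup of $A_0$. By maximality it has a power in $A_0$. So $P$ commensurates $A_0$, and we obtain $\rho:P\to GL(A_0\otimes\mathbb Q)$.

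Stable word length is conjugation invariant, and by Theorem B(1) it is comparable to a norm on $A_0$. Hence $\rho(P)$ is bounded.

Let $g\in P$, $M=\rho(g)$ and $e\in A_0$. By Lemma 2.2, the triples $(n,j,v)$ with $n\ge0$, $j\ge1$, $v\in A_0$ and $g^ne^jg^{-n}=v$ form a semilinear set. Every $n$ occurs. So for some $d>0$ we have, in additive notation,
$$M^{n_0+sd}e=\frac{v_0+sv_1}{j_0+sj_1}\qquad(s\ge0).$$
This sequence is bounded, and therefore converges. Its successive differences tend to zero. Since the negative powers of $M$ are bounded, $M^de=e$.

Thus $M$ has finite order. So a power of $g$ centralises a finite-index subgroup of $A_0$, and $P\setminus\{1\}$ is exactly the class. This proves the first two properties.

By the theorems of Schur and Minkowski, the periodic group $\rho(P)\le GL_r(\mathbb Q)$ is finite, of order bounded in terms of $r$. Put $A_P=\ker\rho$. Any $x,y\in A_P$ centralise a finite-index subgroup $A_1$ of $A_0$. The group $\langle x,y,A_1\rangle$ is virtually abelian by Theorem B(2), so its periodic quotient by $A_1$ is finite. A torsion-free group whose centre has finite index is abelian. Hence $A_P$ is abelian. ∎

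Elements of the groups $A_P$ are called *translations*. Every $N$-th power is a translation. We use three consequences of the lemma freely.

- An element that conjugates a nontrivial element of $P$ into $P$ belongs to $P$.
- An element of $G$ has only finitely many conjugates in $A_P$.
- An element that commutes with a nonzero power of a translation commutes with that translation.

Let $\widehat G$ be the abstract free product of all the groups $A_P$. For $n\in\mathbb Z$, let $\theta_n:\widehat G\to G$ be the homomorphism that sends each translation $a$ to $a^n$. The next result is an analogue of Baumslag's big powers lemma for free groups [Ba].

**Proposition 4.2.** *If $u\in\widehat G$ and $\theta_n(u)$ lies in the flat $P$ for infinitely many $n$, then $u\in A_P$.*

*Proof.* A *bridge* of length $m\ge1$ consists of flats $P_0,\dots,P_{m+1}$, with consecutive ones distinct, and elements $1\ne g_i\in A_{P_i}$ for $1\le i\le m$, such that
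$$y(n)=g_1^n\cdots g_m^n\quad\text{satisfies}\quad y(n)P_{m+1}y(n)^{-1}=P_0$$
for infinitely many $n$. A counterexample to the proposition gives a bridge, after any first or last syllable in $A_P$ is removed. Take a bridge with $m$ minimal.

*Normalisation.* Inverting the $g_i$ if necessary, assume infinitely many of these $n$ are positive. Fix $1\ne t'\in A_{P_{m+1}}$. For some $t\in A_{P_0}$, the equation $y(n)t'y(n)^{-1}=t$ has infinitely many positive solutions. By Lemma 2.2 it holds on a progression $n_0+d\mathbb N$ with $d>0$.

Put $z_i(n)=g_1^n\cdots g_{i-1}^n$ and $h_i=z_i(n_0)g_i^dz_i(n_0)^{-1}$. Then $y(n_0+dn)=h_1^n\cdots h_m^n\,y(n_0)$. Consecutive terms of $t,h_1,\dots,h_m,t$ lie in distinct flats. Replacing $g_i$ by $h_i$, we may assume that $P_{m+1}=P_0$ and that $y(n)$ commutes with $t$ for all $n\ge0$.

For large $n$, the flats
$$P_0,\qquad z_i(n)P_iz_i(n)^{-1}\quad(1\le i\le m)\tag{4}$$
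are pairwise distinct. Consecutive ones always are, and any other coincidence for infinitely many $n$ would give a shorter bridge.

*A long equation.* Let $M=2k+2$. Put $(c_j,\sigma_j)=(g_1,1)$ for odd $j$, and $(c_j,\sigma_j)=(t,-1)$ for even $j$. With all exponents independent unknowns in $\mathbb N$, define
$$U_j=g_2^{x_{j,2}}\cdots g_m^{x_{j,m}},\qquad Z_0=g_1^{x_0},\qquad Z_j=c_j^{o_j}Z_{j-1}c_j^{-o_j'}U_j^{\sigma_j}\quad(1\le j\le M).$$
Consider the equation $Z_M=g_1^{x_\infty}$. Setting every $x$-coordinate equal to $n$, and $o_j'=o_j$ arbitrary, gives a solution $v(n,o)$. Indeed, the $Z_j$ then alternate between $g_1^n$ and $y(n)$.

Write the solution set as a union of $\nu$ linear sets as in Lemma 2.2. Fix $q>\nu M$, and then fix a very large $n$. One linear set contains $v(n,o)$ for more than $Mq^{M-1}$ points $o\in\{1,\dots,q\}^M$. In each coordinate direction, at most $q^{M-1}$ of these points are alone on their line. So one of them, $o$, has for every $j$ a companion among them that differs from it only in coordinate $j$.

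In an expression for $v(n,o)$, the periods with a nonzero $o$- or $o'$-coordinate are used at most $2Mq$ times. Since $n$ is large, the linear set therefore has a period $p\ne0$ that vanishes on those coordinates.

Let $Z_j(s)$ and $U_j(s)$ be the values at the solution $v(n,o)+sp$. Compare this with the solution obtained by adding $sp$ to the $j$-th companion. It follows that $Z_{j-1}(s)$ commutes with a nonzero power of $c_j$, and so with $c_j$. Hence
$$Z_j(s)=Z_{j-1}(s)U_j(s)^{\sigma_j},$$
and $Z_j(s)$ lies in $P_1$ for even $j$ and in $P_0$ for odd $j$.

*The period vanishes.* Since $p$ has at most $2k$ nonzero entries, some $U_j(s)$ is constant in $s$. For this $j$,
$$Z_j(s)Z_j(0)^{-1}=Z_{j-1}(s)Z_{j-1}(0)^{-1}\in P_0\cap P_1=1.$$
So $Z_j$ is constant.

Now take any $j$ for which one of $Z_{j-1},Z_j$ is constant. Let $E(s)$ be the one with even index and $O(s)$ the one with odd index. Then $E(s)U_j(s)=O(s)$, $E(0)=g_1^n$ and $O(0)=y(n)$. Put $f_i=z_i(n)g_i^{p_{j,i}}z_i(n)^{-1}$, where $p_{j,i}$ is the $x_{j,i}$-entry of $p$. Then
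$$f_2^s\cdots f_m^s=g_1^nU_j(s)y(n)^{-1}=\big(g_1^nE(s)^{-1}\big)\big(O(s)y(n)^{-1}\big).$$
The right side lies in $P_0$ for all $s$, or in $P_1$ for all $s$. Since the flats (4) are distinct, the nontrivial $f_i$ would form a shorter bridge. So all $p_{j,i}$ vanish, and both $Z_{j-1}$ and $Z_j$ are constant.

Propagating this in both directions gives $p=0$, a contradiction. ∎

**Corollary 4.3.** (a) *If $1\ne u\in\widehat G$, then $\theta_n(u)=1$ for only finitely many $n$.*

(b) *If the $g_i$ are translations and $x_0g_1^nx_1\cdots g_m^nx_m=1$ for infinitely many $n$, then this holds for all $n\in\mathbb Z$.*

*Proof.* Part (a) follows from the proposition and torsion-freeness. For (b), fix a solution $n_0$. The value at $n_0+n$ is $\theta_n(u)$, where $u\in\widehat G$ is a product of conjugates of the $g_i$. Apply (a). ∎

## 5. Shortening words

A *word function* on a group $\Gamma$ is a map $\eta\mapsto x_0\psi_1(\eta)^{\pm1}x_1\cdots\psi_m(\eta)^{\pm1}x_m$, where $x_i\in G$ and the $\psi_i:\Gamma\to G$ are homomorphisms. Let $\Gamma^N$ be the subgroup generated by $N$-th powers.

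**Lemma 5.1.** (a) *Let $S$ be a subsemigroup that generates $\Gamma$ as a group. A word function that is trivial on $S$ is trivial on $\Gamma$. One that maps $S$ into a flat $P$ maps $\Gamma$ into $P$.*

(b) *If finitely many word functions are each nontrivial somewhere on $\Gamma^N$, then they are all nontrivial at a common point of $\Gamma^N$.*

*Proof.* (a) Induct on the number of inverse factors in a product of elements of $S^{\pm1}$. If $h(\alpha\gamma^{Nn-1}\beta)=1$ for all $n\ge1$, then $h(\alpha\gamma^{-1}\beta)=1$ by Corollary 4.3(b). For the second statement, apply the first to $[h^N,t]$, where $1\ne t\in A_P$.

(b) The given points all lie in a family $\gamma_1^{Nn_1}\cdots\gamma_q^{Nn_q}$ with $n\in\mathbb Z^q$. If a word function is nontrivial at $n$, then by Corollary 4.3(b) it remains so for all but finitely many changes of any one coordinate. We can therefore make the points agree one coordinate at a time. ∎

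Call a homomorphism to $G$ *admissible* if its image lies in some $A_P$ or lies in no flat. Two nontrivial admissible homomorphisms on $\Gamma$ are *linked* if they are equal or their images lie in the same flat. This is an equivalence relation.

A pointwise product $\prod\psi_i^{e_i}$ of admissible homomorphisms can be *reduced* by repeatedly deleting trivial factors and merging consecutive linked factors. Two factors with images in $A_P$ merge into one homomorphism to $A_P$. For other linked factors we add the exponents.

**Lemma 5.2.** *A nonempty reduced product is not identically $1$. If all its values lie in a flat $P$, then it has a single factor, with image in $A_P$.*

*Proof.* We first show that nontrivial admissible $\psi,\chi$ are linked if $[\psi(\eta)^N,\chi(\eta)^N]=1$ on $\Gamma^N$. Assume that their images do not lie in a common flat.

By Lemma 5.1(b), after taking an $N$-th power, there is $a\in\Gamma^N$ for which $\psi(a)$ and $\chi(a)$ are nontrivial translations. They lie in the same flat $Q$. By symmetry, assume $\psi(\gamma)\notin Q$ for some $\gamma$, and put $b=\gamma a\gamma^{-1}$. Then $\psi(b)$ and $\chi(b)$ are nontrivial translations in a common flat $Q'\ne Q$.

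In $\widehat G$ put $U=(\psi(a)\psi(b))^N$ and $V=(\chi(a)\chi(b))^N$. The hypothesis at $a^nb^n$ gives $\theta_n([U,V])=1$ for all $n$. So $UV=VU$. Comparing the first two syllables gives $\psi(a)=\chi(a)$ and $\psi(b)=\chi(b)$.

The same argument applies to $\eta a\eta^{-1}$ and $\eta b\eta^{-1}$ for any $\eta\in\Gamma$. Thus $\chi(\eta)^{-1}\psi(\eta)$ centralises $\psi(a)$ and $\psi(b)$, and lies in $Q\cap Q'=1$. So $\psi=\chi$.

Now take a nonempty reduced product. By this observation and Lemma 5.1(b), there is $\eta$ for which the $\psi_i(\eta)$ are nontrivial translations, with consecutive ones in distinct flats. Evaluate the product at $\eta^n$ and apply Proposition 4.2 and Corollary 4.3(a). ∎

In the next proposition it is essential that $\Phi$ is chosen before $R$ and $\varepsilon$.

**Proposition 5.3.** *Let $L\subseteq X^*$ have dimension $k'$. There is a finite set $\Phi$ of admissible homomorphisms with the following property.*

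*Let $Y\to X$ be a map of finite alphabets, with some letters of $Y$ marked. Let $R\subseteq Y^*$ be regular, let $L_R$ be the set of words of $R$ that project into $L$, and let $\varepsilon>0$. Then there is $B$ such that, for every $w\in L_R$ with $|w|\ge B$ and at least $\varepsilon|w|$ marked letters, there are factorisations*
$$w=x_0a_1x_1\cdots a_mx_m,\qquad w'=x_0a_1'x_1\cdots a_m'x_m\in L_R,$$
*where $m\le2k'$, $|a_i|\le B$, and $w'$ has fewer marked letters than $w$.*

*Moreover, let $p_i\in G$ be the value of the prefix of $w$ before $a_i$. There are $\varphi_1,\dots,\varphi_m\in\Phi$ with a common domain $\Delta$, an element $\delta\in\Delta$, signs $\sigma_i$, and conjugates $\psi_i=z_i\varphi_iz_i^{-1}$, such that:*

(i) $d(z_i,p_i)\le B$ *and* $|\varphi_i(\delta)|\le B$;

(ii) $p_i\,a_i'a_i^{-1}\,p_i^{-1}=\psi_i(\delta)^{\sigma_i}$ *in $G$;*

(iii) *if every word of $L$ represents $1$, then $\prod_i\psi_i^{\sigma_i}$ is identically $1$; if every word of $L$ represents an element of a flat $P$, then this product takes values in $P$.*

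*Proof.* Fix a grammar for $L$. Consider a nonterminal and an idempotent shape of a loop at it. With the notation of (1) and $m=2|J|$, define, for loops of that shape,
$$\langle c,d\rangle=\big(\ell_j(c,d),\,r_j(c,d)^{-1}\big)_{j\in J}\in G^m,\qquad \langle d_0,\dots,d_n\rangle=\prod_{i=1}^n\langle d_{i-1},d_i\rangle.$$
Fix one such loop $o$. The elements $\langle o,\dots,o\rangle$, with arbitrary intermediate terms, form a semigroup $S$. Let $\Gamma$ be the subgroup of $G^m$ that it generates.

For each coordinate projection of $\Gamma$ whose image lies in a flat $P$, take the preimage of $A_P$. Let $\Delta$ be the intersection of these preimages. It is normal in $\Gamma$, of index at most $N^m$. All coordinate projections are admissible on $\Delta$, because $G$ is torsion-free and the normaliser of a nontrivial subgroup of a flat lies in that flat. Let $\Phi$ consist of these restricted projections, for all nonterminals and idempotent shapes.

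The usual product with a finite automaton gives a grammar for $L_R$. Its derivation trees project to those of $L$, preserving shapes. By Lemma 2.1(c), a tree for $w$ contains consecutive loops $c_0,\dots,c_n$ of one idempotent shape, where $n=2N^{2k'}$. Each has a marked letter, and together they have boundedly many letters. We use the same names for their projections.

Let the $a_i$ be the products of $\ell$'s and the products of $r$'s in (1), in their order in $w$. Number the coordinates of $G^m$ accordingly. Put $\sigma_i=1$ for the former and $\sigma_i=-1$ for the latter, and define
$$F(g)=x_0g_1^{\sigma_1}x_1\cdots g_m^{\sigma_m}x_m\qquad(g\in G^m).$$
By (1), $F(\langle c_0,d_1,\dots,d_l,c_n\rangle)$ is the value of a word of $L$ for any intermediate loops $d_i$ of this shape.

Put $\alpha=\langle c_0,o\rangle$, $\beta=\langle o,c_n\rangle$ and $\gamma=\langle c_0,c_1,\dots,c_n\rangle$. The value $g$ of any sequence from $c_0$ to $c_n$ lies in $\alpha\Gamma\beta$, because $\langle o,c_0\rangle\alpha$, $\beta\langle c_n,o\rangle$ and $\langle o,c_0\rangle g\langle c_n,o\rangle$ lie in $S$.

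For $0\le i\le n/2$, let $\gamma^{(i)}$ be the value after deleting $c_1,c_3,\dots,c_{2i-1}$. For some $i<j$ we have $\gamma^{(j)}(\gamma^{(i)})^{-1}\in\alpha\Delta\alpha^{-1}$. Delete only $c_{2i+1},c_{2i+3},\dots,c_{2j-1}$. This gives a word $w'\in L_R$ with fewer marked letters, and a value $\gamma'$.

Splitting the four sequences at $c_{2i}$ gives
$$\gamma=gh,\qquad\gamma'=gh',\qquad\gamma^{(i)}=g'h,\qquad\gamma^{(j)}=g'h'.$$
So $\gamma'\gamma^{-1}$ is the conjugate of $\gamma^{(j)}(\gamma^{(i)})^{-1}$ by $gg'^{-1}=\gamma(\gamma^{(i)})^{-1}\in\alpha\Gamma\alpha^{-1}$. Hence $\delta=\alpha^{-1}\gamma'\gamma^{-1}\alpha$ lies in $\Delta$.

Put $z_i=p_i\alpha_i$ if $\sigma_i=1$, and $z_i=p_ia_i\alpha_i$ otherwise. Then (ii) holds by substitution. Statement (i) holds because the coordinates of $\alpha,\gamma,\gamma'$ have bounded length.

Finally, $F(\alpha S\beta)$ consists of values of words of $L$. Under the hypothesis of (iii), Lemma 5.1(a) shows that $F$ is trivial, or takes values in $P$, on $\alpha\Gamma\beta=\alpha\Gamma\alpha^{-1}\gamma$. Since
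$$F(\alpha\eta\alpha^{-1}\gamma)=\Big(\prod_i\psi_i(\eta)^{\sigma_i}\Big)F(\gamma),$$
statement (iii) follows. ∎

By (ii), if a factor $y$ of $w$ contains $a_i,\dots,a_j$ and avoids the others, then the corresponding factor $y'$ of $w'$ satisfies
$$p\,y'y^{-1}p^{-1}=\psi_i(\delta)^{\sigma_i}\cdots\psi_j(\delta)^{\sigma_j},\tag{5}$$
where $p$ is the prefix of $w$ before $y$.

**Lemma 5.4.** *Every flat $P$ is finitely generated.*

*Proof.* Fix $1\ne t\in A_P$. Take a grammar for the words $ya^iy'b^j$ with $yt^iy't^{-j}=_G1$. Here $y\in X^*$, the word $y'$ is over a disjoint copy of $X$, and $a,b$ are new letters.

Keep only the derivation trees containing an idempotent loop that has a letter, but no letters other than $a,b$. A finite tree automaton can check this condition. So the words $y$ arising from these trees form a multiple context-free language $L$.

By Lemma 2.1(b), applied to $ya^iy^{-1}b^i$ with $i$ large, $L$ contains every word representing an element of $A_P$. Conversely, if $y\in L$, repeating the loop gives a second solution with the same $y,y'$. Hence $yt^{i'}y^{-1}=t^{j'}$ with $(i',j')\ne(0,0)$, and $y$ represents an element of $P$.

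Apply Proposition 5.3 to $L$, with $R=X^*$ and all letters marked. For each long $w\in L$ we get a shorter $w'\in L$ with $w'w^{-1}=\prod\psi_i(\delta)^{\sigma_i}$. By (iii) and Lemma 5.2, this equals a product of some of those $\psi_i(\delta)^{\sigma_i}$ that lie in $A_P$. By (i), these are conjugates of elements of bounded length, so they range over a finite set.

By induction on length, the values of $L$ lie in a finitely generated subgroup of $P$. That subgroup contains $A_P$, so it has finite index. ∎

## 6. Relative hyperbolicity

**Proposition 6.1.** *$G$ is hyperbolic relative to finitely many flats.*

*Proof.* Take $\Phi$ from Proposition 5.3 for the word problem. Let $\mathcal P$ represent the conjugacy classes of flats that contain the image of a nontrivial member of $\Phi$. Let $\hat d$ be the metric of the Cayley graph on $X\sqcup\bigsqcup_{P\in\mathcal P}(P\setminus\{1\})$. An edge labelled from some $P$ is *peripheral*, and lies in a left coset of $P$.

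By Bowditch's definition [Bo2], it suffices to prove that this graph is hyperbolic and that the coned-off Cayley graph is fine. Fineness means that each edge lies in only finitely many circuits of each length.

Write the elements of each $P\in\mathcal P$ as $e_1^{n_1}\cdots e_r^{n_r}\tau$, using a basis of $A_P$ and a finite transversal. Spell each $e_i^{\pm1}$, each $\tau$, and each $x\in X$ by a nonempty word in its own private copies of letters of $X$. Mark the last letter of each $\tau$ and each $x$. Every edge is now spelled by a *block* whose only marked letter is its last. Let $R$ be the regular language of concatenations of blocks.

*Step 1. There is $C$ such that a closed path with $n\ge1$ edges, whose peripheral edges lie in distinct cosets, is spelled by at most $Cn$ letters.*

Otherwise Lemma 2.1(b) gives an idempotent loop with letters but no marks. Insert $s$ more copies of it. The word stays in $R$, so the exponents in each block change linearly in $s$. Some exponent does change, since the length grows.

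Both words represent $1$, so we obtain $h_1^s\cdots h_l^s=1$ for all $s\ge0$. Here $l\ge1$, and the $h_i$ are nontrivial translations in the stabilisers of distinct cosets. These stabilisers are distinct flats, contradicting Corollary 4.3(a).

Step 1 implies fineness, since a circuit visits each cone vertex at most once.

*Step 2. There is $\rho$ such that every closed path with more than $4\rho$ edges has two vertices whose $\hat d$-distance is at most $\rho$ and is less than their distance along the closed path.*

Take $B$ from Proposition 5.3 for $R$ and $\varepsilon=1/C$. We claim that $\hat d(z_i,z_j)$ is uniformly bounded whenever $\psi_i$ and $\psi_j$ are linked.

If their images lie in one flat, then $z_ig_iP=z_jg_jP$ for some $P\in\mathcal P$, with $g_i,g_j$ depending only on $\varphi_i,\varphi_j$. Otherwise $z_i^{-1}z_j$ conjugates $\varphi_j$ to $\varphi_i$. At most one element does so, because a subgroup lying in no flat has trivial centraliser. Since $\Phi$ is finite, the claim follows.

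By (i), there is therefore $K$ such that, for linked indices, the blocks in which $a_i$ and $a_j$ start have initial vertices at $\hat d$-distance at most $K$. Put $K'=B+K+2$ and $\rho=2k(2K'+1)$.

Suppose a closed path violates Step 2. Its arcs with at most $\rho$ edges are geodesic. Its peripheral edges lie in distinct cosets, since two in one coset would give a shortcut. By Step 1, Proposition 5.3 applies to its word $w$.

For each $i$, take the edge in which $a_i$ starts, together with $K'$ edges on either side. The components of the union of these arcs have at most $\rho$ edges. Each $a_i$ lies in the interior of a component, and linked indices belong to the same component.

We claim that each component has the same value in $w'$ as in $w$. First suppose that it does not contain the base point in its interior, so that its indices form an interval. Reduce separately the parts of $\prod\psi_i^{\sigma_i}$ before, within and after that interval. If the middle part remained nonempty, the concatenation would be a nonempty reduced product. This contradicts (iii) and Lemma 5.2. So the claim follows from (5). For a component containing the base point, apply this argument to the complementary arc and use $w=_Gw'=_G1$.

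Some component has fewer marked letters in $w'$ than in $w$. It is still a concatenation of blocks. So it spells a shorter path with the same value as a geodesic, which is a contradiction.

*Step 3.* The shortcut in Step 2 splits a closed path of length $n>4\rho$ into closed paths of lengths $n_1,n_2<n$, with $n_1+n_2\le n+2\rho$. By induction, every closed path of length $n$ is filled by at most $\max(1,n-3\rho)$ cells of perimeter at most $4\rho$. This linear isoperimetric inequality implies hyperbolicity. ∎

## 7. Good hyperbolic planes

In Sections 7 and 8, $G$ is finitely generated, not virtually abelian, and hyperbolic relative to a finite, possibly empty, family of infinite finitely generated virtually abelian subgroups. We call their conjugates peripheral too. A *maximal elementary subgroup* is a peripheral subgroup, or a maximal two-ended subgroup that lies in no peripheral subgroup.

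We use two standard facts.

- **(R1)** Two-ended subgroups may be removed from the peripheral family. Finitely many conjugacy classes of two-ended maximal elementary subgroups may be added to it [Os].
- **(R2)** A quasi-geodesic with endpoints near a peripheral coset stays uniformly near that coset [DS, Lemma 4.15].

Call a quasi-isometric embedding $f:\mathbb H^2\to G$ *good* if the following holds for each maximal elementary subgroup $P$.

> For each $r$ there is $r'$ such that, among any three points of a circle in $\mathbb H^2$ whose images lie within $r$ of one left coset of $P$, two are at distance at most $r'$.

**Lemma 7.1.** *This condition always holds when $P$ is two-ended.*

*Proof.* By (R1), assume $P$ is peripheral. Name the points $x,y,z$ so that $f(y)$ lies between the other two along the quasi-line $gP$. By (R2), $f([x,z])$ stays near $gP$, so it passes near $f(y)$. Thus $y$ is boundedly close to the chord $[x,z]$.

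By thinness of triangles, a point of a chord at distance at least $s$ from both ends is at distance at least $s-O(1)$ from the circle. So $y$ is boundedly close to $x$ or $z$. ∎

**Proposition 7.2.** *If $G$ is also torsion-free and one-ended, then it admits a good embedding of $\mathbb H^2$.*

The proof uses the following published results. All splittings are nontrivial.

- **Bonk–Kleiner [BK].** A hyperbolic group that is not virtually free contains a quasi-isometrically embedded $\mathbb H^2$.
- **Mackay–Sisto [MaS, Theorem 1.3].** Suppose a one-ended group is hyperbolic relative to virtually nilpotent subgroups that are not virtually cyclic, and does not split over a subgroup of a peripheral subgroup. Then it contains a quasi-isometrically embedded $\mathbb H^2$ that is *transversal*: it meets the $r$-neighbourhood of each peripheral coset in a set of diameter bounded in terms of $r$.
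- **Bowditch [Bo1, Theorems 1.3 and 1.4].** A one-ended group $G$ as above has a maximal peripheral splitting. This is a cocompact action on a bipartite tree, whose vertices of one colour correspond to the peripheral subgroups. The stabiliser of a vertex of the other colour is hyperbolic relative to its incident edge groups. It does not split relative to them over a finite or parabolic subgroup.
- **Bowditch [Bo1, Proposition 5.2].** If the peripheral subgroups are one-ended and the group splits over a parabolic subgroup, then it has such a splitting relative to the peripheral subgroups.
- **Wilton [Wi, Theorem 18].** A finitely generated fundamental group of a graph of groups with infinite cyclic edge groups is one-ended if every vertex group is freely indecomposable relative to its edge groups. (We use this only for groups that are not virtually cyclic.)
- **Guirardel–Levitt [GL, §2].** Suppose the edge stabilisers of a tree $T_1$ are elliptic in $T_2$, but those of $T_2$ are not all elliptic in $T_1$. Then the group splits over an infinite-index subgroup of an edge stabiliser of $T_2$.

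*Proof.* Remove the cyclic peripheral subgroups. If none remain, use Bonk–Kleiner and Lemma 7.1.

Otherwise let $T$ be the tree of the maximal peripheral splitting, and let $H$ be the stabiliser of a non-peripheral vertex $v$. Let the edges $e_i$ represent the $H$-orbits of edges at $v$. Let $P_i$ stabilise the other end of $e_i$, and put $E_i=H\cap P_i$. The $E_i$ are nontrivial because $G$ is one-ended. The group $H$ meets at least two peripheral subgroups nontrivially, so it is not virtually abelian.

*Doubling.* If no $E_i$ is cyclic, put $D=H$. Otherwise let $D$ be the fundamental group of the graph of groups with two vertex groups, both copies of $H$, and one edge for each cyclic $E_i$, identifying its two copies.

Gluing relatively hyperbolic groups along peripheral subgroups preserves relative hyperbolicity [Da]. So $D$ is hyperbolic relative to the copies of the $E_i$. By (R1), it is also hyperbolic relative to the noncyclic ones alone. We verify the Mackay–Sisto hypotheses for this smaller family.

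The noncyclic $E_i$ are one-ended, so they are elliptic in every free splitting of $H$. Hence $H$ is freely indecomposable relative to the cyclic $E_i$. So $D$ is one-ended, by Stallings' theorem if $D=H$ and by Wilton's otherwise.

Suppose $D$ splits over a parabolic subgroup, with tree $T'$. We may assume that the noncyclic $E_i$ and their copies are elliptic in $T'$. The cyclic $E_i$ are elliptic too: otherwise Guirardel–Levitt, applied to $T'$ and the tree of the double, would give a free splitting of $D$.

By the property of the maximal peripheral splitting, each vertex group of the double now fixes a vertex of $T'$. A cyclic $E_i$ fixes no edge of $T'$, so adjacent vertex groups in the tree of the double fix the same vertex. Thus $D$ fixes a vertex, a contradiction.

We obtain a transversal embedding $f_0:\mathbb H^2\to D$.

*Mapping the double into $G$.* For each cyclic $E_i$, choose $p_i\notin E_i$ in an abelian normal subgroup of finite index in $P_i$. This is possible because $P_i$ has rank at least two.

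Grow a subtree of $T$ from $v$ as follows. At a vertex $gv$ already reached, consider each unused edge $ghe_i$ with $h\in H$ and $E_i$ cyclic, choosing one $h$ for each edge. Add this edge and its *twin* $ghp_ie_i$. The twin leads to the new vertex $ghp_iv$.

Take the cosets $gH$ of the vertices reached. Join them along twin edges by matching $ghx$ with $ghp_ix$ for $x\in E_i$. The result is a copy of the tree of spaces of $D$. Matched points are at distance $|x^{-1}p_ix|$ in $G$, which is bounded. So we obtain a coarsely Lipschitz map $\iota:D\to G$, which need not be a homomorphism.

In the tree of spaces of $G$ over $T$, a path that leaves the union of these cosets through an edge space must next return through the same edge space or its twin. Each $E_i$ is undistorted in the virtually abelian group $P_i$, and hence in $G$. So each excursion can be replaced by a path in the tree of spaces of $D$ that is at most a constant factor longer. Therefore $\iota$ is a quasi-isometric embedding.

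Similarly, all paths from this union to a given peripheral coset pass through one edge space or its twin. So the preimage under $\iota$ of the $r$-neighbourhood of that coset lies uniformly near a single coset of a copy of some $E_i$.

If $E_i$ is noncyclic, transversality gives the required condition for $\iota f_0$. If $E_i$ is cyclic, Lemma 7.1 applied in $D$ gives it. Lemma 7.1 applied in $G$ handles the remaining maximal elementary subgroups. So $\iota f_0$ is good. ∎

## 8. Large circles have no derivations

Let $\partial G$ be the Bowditch boundary, an infinite compact metrisable space. A sequence $g_n$ is *$(a,b)$-collapsing* if $g_n\to a$ locally uniformly on $\partial G\setminus\{b\}$. Its inverse sequence is then $(b,a)$-collapsing. We use three further standard facts.

- **(R3)** Every sequence tending to infinity in $G$ has a collapsing subsequence. Infinite point stabilisers lie in maximal elementary subgroups. A peripheral subgroup $P$ is the stabiliser of a point $\xi_P$, and sequences tending to infinity in $P$ are $(\xi_P,\xi_P)$-collapsing [Bo2].
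- **(R4)** Let $A$ have finite index in a peripheral subgroup $P$. If $g_n$ is $(a,b)$-collapsing and each $g_n$ is shortest in $Ag_n$, then $a\ne\xi_P$. Indeed, the nearest-point projections of these $g_n$ to $P$ stay bounded, whereas convergence to $\xi_P$ forces them to infinity (see [Si] for projections).
- **(R5)** If $g_n$ is $(a,b)$-collapsing, $h_n$ is $(a',b')$-collapsing, and $c\in G$ satisfies $ca'\ne b$, then $g_nch_n$ is $(a,b')$-collapsing. This is immediate from the definition.

**Proposition 8.1.** *If $G$ admits a good embedding of $\mathbb H^2$, then $G$ is not MCF.* (Torsion is allowed.)

*Proof.* Suppose $G$ is MCF. Choose points at roughly unit spacing on a circle of radius $n$, and join their images by nonempty paths of bounded length. This gives a word $\lambda_n$ representing $1$.

*Cutting and pasting.* In a derivation of $\lambda_n$, choose a node that derives between $\varepsilon|\lambda_n|$ and $|\lambda_n|/2$ letters, where $\varepsilon>0$ depends only on the grammar. Cyclically,
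$$\lambda_n=w_1(n)u_1(n)\cdots w_s(n)u_s(n),$$
where the $w_i(n)$ are the words derived at the node. Pass to a subsequence on which the nonterminal and the order of its components are constant. Exchanging subtrees gives
$$w_1(n)u_1(m)\cdots w_s(n)u_s(m)=_G1\quad\text{for all }m,n.\tag{6}$$

We may assume that each of these words is constant or has length tending to infinity. Merging a constant word with its two neighbours preserves (6). Both families have unbounded total length, so we reach a decomposition in which all $2s$ lengths tend to infinity.

The division points then come from points of the circle whose pairwise distances tend to infinity. So all $w_i(n)$ and $u_i(n)$ tend to infinity in $G$, and (6) forces $s\ge2$. From now on we regard them as group elements, with indices modulo $s$.

*Normalisation.* After passing to subsequences, each index $i$ is of one of two kinds.

- It is *regular* if no right coset of a maximal elementary subgroup contains infinitely many $u_i(m)$.
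- It is *singular* if all $u_i(m)$ lie in one coset $A_ic_i$, where $A_i$ is an abelian subgroup of finite index in a maximal elementary subgroup $P_i$.

For singular $i$, move $c_i$ into $w_{i+1}$. This moves a division point by a bounded amount and gives $u_i(m)\in A_i$. By (R1), assume that all these $P_i$ are peripheral, and write $\xi_i=\xi_{P_i}$. For regular $i$, put $A_i=1$.

Apply goodness to three consecutive division points of $\lambda_n$. It shows:

$(\ast)$ If $i$ is singular, no left coset of $P_i$ contains infinitely many $w_i(n)$, and no right coset of $P_i$ contains infinitely many $w_{i+1}(n)$.

Let $v_i(n)$ be a shortest element of $A_{i-1}w_i(n)A_i$. Since the $A_i$ are abelian, a conjugate of (6) reads
$$\prod_{i=1}^s v_i(n)\,q_i(n)\,u_i(m)=1,\qquad q_i(n)\in A_i.\tag{7}$$
Pass to a subsequence so that each $q_i(n)$ is constant or tends to infinity, and each $v_i(n)$ is constant or $(a_i,b_i)$-collapsing. We record three observations.

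1. If $v_i$ is constant, then $i-1$ and $i$ are both singular and $v_i\xi_i\ne\xi_{i-1}$. The first statement follows from $w_i(n)\to\infty$ and $(\ast)$. If the second failed, then $v_iP_iv_i^{-1}=P_{i-1}$ and $w_i(n)\in v_iP_i$, contradicting $(\ast)$.
2. If $v_i$ is not constant, then $a_i\ne\xi_{i-1}$ when $i-1$ is singular, and $b_i\ne\xi_i$ when $i$ is singular. This is (R4).
3. If $i$ is regular, then $u_i(m)a_{i+1}\ne b_i$ for all large $m$. Otherwise infinitely many $u_i(m)$ would lie in one right coset of the stabiliser of $b_i$, contradicting regularity by (R3).

*The contradiction.* Suppose all indices are regular, and fix a large $m$. By observations 1 and 3 and (R5), the left side of (7) is collapsing as $n\to\infty$. This is impossible for a constant sequence.

Otherwise, cut the cyclic product (7) at the singular factors $q_i(n)u_i(m)$. Between them lie strings
$$v_j(n)u_j(m)v_{j+1}(n)\cdots v_l(n)$$
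in which the indices $j,\dots,l-1$ are regular. Such a string is either a single constant $v_j$, or, for each large fixed $m$, it is $(a_j,b_l)$-collapsing as $n\to\infty$.

Choose $n=n(m)$ growing fast enough that the nonconstant strings remain $(a_j,b_l)$-collapsing as $m\to\infty$, and that every singular factor tends to infinity. The singular factor at $i$ is then $(\xi_i,\xi_i)$-collapsing.

Start the cyclic product at a singular factor. By observations 1 and 2 and (R5), the whole product is collapsing. But it is constantly $1$, a contradiction. ∎

**Proof of Theorem B(3).** A hyperbolic group that is not virtually free has a good embedding of $\mathbb H^2$, by Bonk–Kleiner and Lemma 7.1. Apply Proposition 8.1. ∎

**Proof of Theorem A.** Let $G$ be torsion-free and MCF. By the theorems of Grushko and Stallings, it is a free product of finitely many infinite cyclic groups and finitely generated one-ended groups. Each factor is MCF.

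By Lemmas 4.1 and 5.4 and Proposition 6.1, each one-ended factor is hyperbolic relative to finitely generated virtually abelian subgroups. By Propositions 7.2 and 8.1, it is virtually abelian.

So $G=G_1*\dots*G_r$, where each $G_i$ has a free abelian normal subgroup $A_i$ of finite index. By the Kurosh subgroup theorem, the finite-index kernel of $G\to\prod G_i/A_i$ is a free product of free abelian groups. The virtually torsion-free case follows by passing to a finite-index subgroup.

Conversely, free abelian groups of finite rank are MCF [Ho], and the class is closed under free products [KS] and finite-index overgroups [GKS]. ∎

## References

- [Ba] G. Baumslag, On generalised free products, *Math. Z.* 78 (1962).
- [BGMP] F. Baschenis, O. Gauwin, A. Muscholl, G. Puppis, Untwisting two-way transducers in elementary time, *LICS* 2017.
- [BK] M. Bonk, B. Kleiner, Quasi-hyperbolic planes in hyperbolic groups, *Proc. AMS* 133 (2005).
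- [Bo1] B. Bowditch, Peripheral splittings of groups, *Trans. AMS* 353 (2001).
- [Bo2] B. Bowditch, Relatively hyperbolic groups, *Internat. J. Algebra Comput.* 22 (2012).
- [Da] F. Dahmani, Combination of convergence groups, *Geom. Topol.* 7 (2003).
- [DEFL] A. Duncan, M. Elder, L. Frenkel, M. Lyu, A substitution lemma for multiple context-free languages, arXiv:2509.02117.
- [DS] C. Druţu, M. Sapir, Tree-graded spaces and asymptotic cones of groups, *Topology* 44 (2005).
- [Du] M. Dunwoody, The accessibility of finitely presented groups, *Invent. Math.* 81 (1985).
- [EKO] M. Elder, M. Kambites, G. Ostheimer, On groups and counter automata, arXiv:math/0611188.
- [GKS] R. Gilman, R. Kropholler, S. Schleimer, Groups whose word problems are not semilinear, *Groups Complex. Cryptol.* 10 (2018); arXiv:1804.09609.
- [GL] V. Guirardel, G. Levitt, JSJ decompositions of groups, *Astérisque* 395 (2017).
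- [Gr] M. Gromov, Groups of polynomial growth and expanding maps, *Publ. Math. IHÉS* 53 (1981).
- [Ho] M.-C. Ho, The word problem of $\mathbb Z^n$ is a multiple context-free language, *Groups Complex. Cryptol.* 10 (2018); arXiv:1702.02926.
- [KKMSY] M. Kanazawa, G. Kobele, J. Michaelis, S. Salvati, R. Yoshinaka, The failure of the strong pumping lemma for multiple context-free languages, *Theory Comput. Syst.* 55 (2014).
- [KS] R. Kropholler, D. Spriano, Closure properties in the class of multiple context-free groups, *Groups Complex. Cryptol.* 11 (2019).
- [MaS] J. Mackay, A. Sisto, Quasi-hyperbolic planes in relatively hyperbolic groups, *Ann. Acad. Sci. Fenn. Math.* 45 (2020); arXiv:1111.2499, final version.
- [MuS] D. Muller, P. Schupp, Groups, the theory of ends, and context-free languages, *J. Comput. System Sci.* 26 (1983).
- [Os] D. Osin, Relatively hyperbolic groups, *Mem. AMS* 179 (2006); and Elementary subgroups of relatively hyperbolic groups and bounded generation, *Internat. J. Algebra Comput.* 16 (2006).
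- [Sa] S. Salvati, MIX is a 2-MCFL and the word problem in $\mathbb Z^2$ is captured by the IO and the OI hierarchies, *J. Comput. System Sci.* 81 (2015).
- [Si] A. Sisto, Projections and relative hyperbolicity, *Enseign. Math.* 59 (2013).
- [SMFK] H. Seki, T. Matsumura, M. Fujii, T. Kasami, On multiple context-free grammars, *Theoret. Comput. Sci.* 88 (1991).
- [Wi] H. Wilton, One-ended subgroups of graphs of free groups with cyclic edge groups, *Geom. Topol.* 16 (2012).
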